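# A Tight Condition Number Barrier for Stochastic Proximal Point and Newton Methods with Subquadratic Memory

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that, in the worst case, implicit steps, subsampled Newton steps and variance reduction cannot improve on the square root of the condition number without nearly quadratic memory. Consider least squares with Gaussian data in dimension $n$ and condition number $\kappa$. Allow a method to perform arbitrary computations on minibatches of size $n/(\kappa\log n)^C$ and to carry $n^2/(\kappa\log n)^C$ bits between iterations. We prove that it needs $\Omega(n\sqrt\kappa)$ samples or $\Omega(\sqrt\kappa)$ full gradients to reach constant relative accuracy. Both bounds are attained, up to a logarithm, with $O(n)$ stored numbers, whereas $O(n)$ samples suffice with $O(n^2)$ stored numbers. This proves a version of a conjecture of Sharan, Sidford and Valiant, with the sharp power of $\kappa$.

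## 1. Introduction

This article concerns the least squares problem

$$
\min_{x\in\mathbb R^n} f(x):=\tfrac12\,\mathbb E\,(\langle a,x\rangle-y)^2, \tag{1.1}
$$

where $(a,y)$ is drawn from a population or uniformly from a finite data set. We write $x^\star$ for the minimizer, $f^\star$ for the optimal value, and $\kappa$ for a bound on the condition number of $\nabla^2f$.

Many stochastic methods do substantial work on each minibatch $\mathcal S_k$ in the hope of becoming insensitive to curvature. An example is the method SNSPP of Milzarek, Schaipp and Ulbrich [18]. Applied to (1.1), it uses a Newton iteration to solve the implicit, variance-reduced equation

$$
x^{k+1}=x^k-\alpha_k\big[\nabla f_{\mathcal S_k}(x^{k+1})-\nabla f_{\mathcal S_k}(\tilde x)+\nabla f(\tilde x)\big]. \tag{1.2}
$$

In the experiments of [18], this method tolerates much longer steps than SVRG, although its proven rates are those of SVRG. One may therefore ask whether some method of this kind combines the small memory of a gradient method with the independence of conditioning of Newton's method. We answer this question in the negative, with no restriction on the form of the update.

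### 1.1. Background and Related Work

The stability of stochastic proximal point steps is studied in [3, 20], and their combination with variance reduction in [18, 22]. For linear systems, solving subproblems on blocks of rows removes the influence of a comparable number of large eigenvalues [11]. Spectra with a few clusters can also be treated efficiently in small memory [16]. For Gaussian data with a general spectrum, the accelerated method of Jain et al. [14] uses $\tilde O(n\sqrt\kappa)$ samples; see [8] for generalized linear prediction.

Oracle lower bounds do not settle our question. The bounds for proximal oracles in [24] hide information inside each component, whereas a sample of (1.1) reveals its component completely. The bounds for second-order methods in [2] restrict the form of the update. Braverman et al. [7] use Wishart matrices to obtain lower bounds for arbitrary methods, but allow only gradient queries.

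Once samples are available, $O(n)$ of them suffice, so a lower bound must use the limit on memory. Raz [19] proved such a bound for learning parities. Sharan, Sidford and Valiant [21] showed that $n^2/4$ bits of memory force $\Omega(n\log\log(1/\varepsilon))$ samples for regression with isotropic Gaussian features. In that setting no gap larger than $\log(1/\varepsilon)$ is possible. They conjectured that, for ill-conditioned Gaussian features, constant accuracy already requires either quadratic memory or $n\cdot\mathrm{poly}(\kappa)$ samples.

Related memory bounds are known for a single pass over a prescribed data set [9] and for nonsmooth or feasibility problems given by an oracle [6, 17]. We are not aware of an earlier bound that is polynomial in $\kappa$ for independent Gaussian samples.

### 1.2. Contributions

- We prove that a method with $T$ samples and $Q$ exact full gradients needs $Q+T/n=\Omega(\sqrt\kappa)$, unless its memory is nearly quadratic or its batches are nearly of size $n$ (Theorem 6.1). Each term is sharp up to a logarithm.
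- We obtain a polynomial separation in sample complexity between memory $n^{2-\delta}$ and quadratic memory, for every $\delta>0$ (Corollary 6.2). The bound also holds for large finite sums (Corollary 6.3).
- We show that, in spectral norm, a method with small memory learns essentially no more about a Gaussian matrix than its action on low-dimensional subspaces (Proposition 5.3). This is the main new tool.

The result falls short of the literal conjecture of [21] in two respects. Our labels contain noise, of variance $O(1/\kappa)$ after scaling to $\|x^\star\|=1$. Our memory threshold is $n^2/(\kappa\log n)^C$ rather than a constant times $n^2$.

## 2. Preliminaries

We use $\|\cdot\|$ for the Euclidean and spectral norms and $\|\cdot\|_F$ for the Frobenius norm. The symbols $\lesssim$ and $O(\cdot)$ hide absolute constants. All projectors are orthogonal. A *standard* vector or matrix has independent $N(0,1)$ entries. We need two known estimates.

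**Proposition 2.1** ([10], [13, Sec. 10]). *Let $G\in\mathbb R^{p\times q}$ be standard, let $B$ be fixed, and let $u\ge0$. Each of the following holds with probability at least $1-e^{-u^2/2}$, the second one for $p\le q$:*

$$
\|GB\|\le\|B\|_F+(\sqrt p+u)\|B\|,\qquad \sigma_{\min}(G)\ge\sqrt q-\sqrt p-u .
$$

**Proposition 2.2** (matrix Freedman inequality [23], integrated form). *Let $Y_t$ be symmetric martingale differences of order $p\ge2$ with $\|Y_t\|\le\ell$ and $\sum_t\mathbb E_{t-1}Y_t^2\preceq vI$ almost surely. Then $\mathbb E\|\sum_tY_t\|\lesssim(\sqrt v+\ell)\log p$.*

## 3. Stochastic Methods with Limited Memory

### 3.1. Assumptions

**Assumption 3.1.**

- **(A1)** Between iterations, the method holds one of at most $2^s$ states.
- **(A2)** Depending on its state, the method requests between $1$ and $b$ independent samples, requests $\nabla f$ at one point, or stops and outputs $\hat x$. Requests are answered exactly. The next state is an arbitrary measurable function of the current state and the answer.
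- **(A3)** Every run uses at most $T$ samples and $Q$ gradients.

All these operations may also depend on the iteration counter and on an independent random seed of unlimited length.

Thus any subproblem on a minibatch may be solved exactly and at no cost. The state of (1.2) consists of the $3n$ machine numbers in $x^k$, $\tilde x$ and $\nabla f(\tilde x)$. Momentum methods, diagonal scaling, limited-memory quasi-Newton methods and low-rank preconditioners are covered as well, whenever the stored numbers fit into $s$ bits.

### 3.2. Hard Instances

Set $d=n+1$, $\gamma=\sqrt{10/\kappa}$ and $d'=\lceil(1+\gamma)d\rceil$. Draw $\Theta\in\mathbb R^{d'\times d}$ with independent $N(0,1/d)$ entries. Given $\Theta$, a sample is

$$
(a,y)=\Theta^\top z+\gamma g\sim N(0,\Sigma),\qquad \Sigma=\Theta^\top\Theta+\gamma^2I, \tag{3.1}
$$

with independent standard $z$ and $g$. Hence $f(x)=\frac12u^\top\Sigma u$ for $u=(x,-1)$, and $\nabla f(x)$ consists of the first $n$ entries of $\Sigma u$.

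**Lemma 3.2.** *Let $\gamma\le1/8$. With probability $1-O(e^{-c\gamma^2d})$, for an absolute constant $c>0$,*

$$
\sigma_{\min}(\Theta)\ge\gamma/4,\quad\|\Theta\|\le3,\quad\|\Theta\|_F\le\sqrt{d'}+1,\quad\tfrac12\le\|\Theta e_d\|^2\le\tfrac32,
$$

*and moreover $2f^\star\le3\gamma$ and $\|x^\star\|^2\gtrsim1/\gamma$. On this event, $f(0)\le1$ and $\gamma^2I\preceq\nab^2 f\preceq10I$.*

Here $\nab^2 f:=\nabla^2 f$ is the Hessian. The proof is in Appendix A.

### 3.3. Framework of the Proof

Let $K=\lceil C_0\gamma^{-1}\log^2d\rceil$, where $C_0$ is a large absolute constant on which the hidden constants do not depend. Put

$$
R=1+Q+\lfloor4T/d\rfloor,\qquad\lambda=1/(180R).
$$

In Sections 4 and 5 and in Appendix B we assume

$$
1\le b\le dK^{-200},\qquad s\le d^2K^{-200},\qquad\lambda\ge\gamma. \tag{3.2}
$$

In particular, $d\ge K^{200}$, $\lambda\ge1/K$ and $R\le K/180$. We use the parameters

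$$
m=\lfloor dK^{-70}\rfloor,\quad\bar s=2d^2K^{-200},\quad\tau=K\sqrt m,\quad k=K^{58},\quad r=dK^{-10},\quad\eta=K^{-4}.
$$

No attempt is made to optimize the exponents. We fix the seed and include the counter in the state, which leaves at most $2^{\bar s}$ states.

The method is now put on a fixed schedule. In a *phase*, we draw a block $Z\Theta+\gamma G$ of $m$ samples, with $Z$ and $G$ standard. We serve sample requests from this block as long as they fit, and discard the remaining rows. A method that has stopped, or is waiting for a gradient, stays idle. The state after a phase is therefore a function of the preceding state and the block.

A *sampling stage* consists of $K^{64}$ phases. An *epoch* consists of $K^6$ sampling stages followed by a *gradient stage*, which serves the pending gradient request, if there is one.

Until the method stops, every epoch serves either a gradient or at least $K^{70}m/2\ge d/4$ samples. Hence it stops within $R$ epochs. These contain at most $K^{71}$ phases and fewer than $K^7$ stages.

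The proof enlarges the knowledge of the method until the unknown part of $\Theta$ is approximately Gaussian. We then show that this enlarged knowledge grows slowly.

## 4. Refining a Single Step

We first add information to the outcome of a phase. The aim is that the gradient of its log-likelihood has small spectral norm, apart from a few combinations of rows named in the outcome itself.

The construction is in the spirit of density-restoring partitions [12]. It uses the relation between message length and Fisher information [5], and the fact that a smooth log-density has a sub-Gaussian gradient; see, e.g., [1]. We prove what we need of both.

**Proposition 4.1.** *Let $\Phi$ be a measurable map from $\mathbb R^{m\times d}$ to a set with at most $2^{\bar s}$ elements. There is a finite set of messages $\omega$, each specifying a value $W_\omega$ and a projector $V_\omega$ on $\mathbb R^m$ of rank at most $4\bar s/m$. There are also positive smooth functions $F_\omega$ with bounded derivatives and $\sum_\omega F_\omega=1$, such that the following holds.*

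*For any $A\in\mathbb R^{m\times d}$, draw $\Omega$ with probabilities $F_\omega(A)$ and set $D=\nabla\log F_\Omega(A)$. Then:*

1. *$W_\Omega$ has the law of $\Phi(A+\gamma G)$, where $G$ is standard;*
2. *$\mathbb E\|(I-V_\Omega)D\|^4\le\tau^4$;*
3. *$H(A):=\mathbb E[D^\top D]$ satisfies $H(A)\preceq\tau^2I$ and $\operatorname{tr}H(A)\le\tau^2\bar s/m$.*

*Proof.* **Construction.** Let $J=1+\lceil\log_2(\bar s/m)\rceil$ and $\sigma=\gamma/\sqrt{J+1}$. Put $r_\ell=2^{J-\ell}$ for $1\le\ell\le J$, and $r_{J+1}=1$. By (3.2), $1\le\bar s/m\le r_1\le2\bar s/m\le m$. With independent standard $G_\ell$, define

$$
A_{J+1}=A,\qquad A_\ell=A_{\ell+1}+\sigma G_\ell\quad(0\le\ell\le J).
$$

We construct symbols $\omega_0,\dots,\omega_J$ and write $\Omega_\ell=(\omega_0,\dots,\omega_\ell)$. Start with $\omega_0=\Phi(A_0)$ and $D_0=0$. Once $\Omega_\ell$ is defined, put

$$
\begin{aligned}
F^{\ell+1}_\omega(B)&=\mathbb P(\Omega_\ell=\omega\mid A_{\ell+1}=B),\\
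D_{\ell+1}&=\nabla\log F^{\ell+1}_{\Omega_\ell}(A_{\ell+1}),\\
\Xi_{\ell+1}&=D_{\ell+1}-\mathbb E[D_\ell\mid\Omega_\ell,A_{\ell+1}].
\end{aligned}
$$

Each $F^{\ell+1}_\omega$ is a Gaussian convolution of a $[0,1]$-valued function. We discard those that vanish identically. The others are positive and have bounded derivatives.

If $\ell<J$, let $\omega_{\ell+1}$ consist of the leading $r_{\ell+1}$ left singular vectors of $\Xi_{\ell+1}$, with entries rounded to multiples of $m^{-2}$. This symbol is a function of $(\Omega_\ell,A_{\ell+1})$. For every $0\le\ell\le J$, the alphabet $\mathcal A_\ell$ of $\omega_\ell$ satisfies

$$
\log|\mathcal A_\ell|\lesssim mr_{\ell+1}\log d. \tag{4.1}
$$

Finally, set $\Omega=\Omega_J$, $F=F^{J+1}$ and $W_\Omega=\omega_0$, and let $V_\Omega$ project onto the span of all rounded vectors. Its rank is at most $2r_1\le4\bar s/m$, and part 1 holds.

**Size of the increments.** Differentiating the convolution gives $D_{\ell+1}=\mathbb E[G_\ell/\sigma\mid\Omega_\ell,A_{\ell+1}]$. Given $(\Omega_{\ell-1},A_{\ell+1})$, the density of $A_\ell$ is

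$$
q(B)\propto\exp\!\big(-\|B-A_{\ell+1}\|_F^2/(2\sigma^2)\big)\,F^\ell_{\Omega_{\ell-1}}(B),
$$

where the last factor is absent for $\ell=0$. Since $-\nabla\log q(A_\ell)=G_\ell/\sigma-D_\ell$, we obtain

$$
\Xi_{\ell+1}=-\mathbb E_q[\nabla\log q\mid\omega_\ell].
$$

The Hessian of the logarithm of a Gaussian convolution is a positive semidefinite matrix minus $\sigma^{-2}I$. Thus $\nabla^2\log q\succeq-2\sigma^{-2}I$, and for every matrix $U$,

$$
1=\int q(B+U)\,dB\ge\mathbb E_q\exp\!\big(\langle U,\nabla\log q\rangle-\|U\|_F^2/\sigma^2\big).
$$

Restrict this expectation to a value of $\omega_\ell$ that has conditional probability $\pi$. Jensen's inequality and optimization over $U$ give

$$
\|\Xi_{\ell+1}\|_F^2\le4\sigma^{-2}\log(1/\pi).
$$

For the realized symbol, $\mathbb P(\log(1/\pi)>\log|\mathcal A_\ell|+u)\le e^{-u}$. Together with (4.1), this yields

$$
\big(\mathbb E\|\Xi_\ell\|_F^4\big)^{1/4}\lesssim\sigma^{-1}\sqrt{mr_\ell\log d},\qquad1\le\ell\le J+1. \tag{4.2}
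$$

**Conclusion.** The Markov property of the $A_\ell$ allows us to add $A_{\ell+2},\dots,A_{J+1}$ to the conditioning in the definition of $\Xi_{\ell+1}$. The enlarged conditioning determines $\Omega$. The tower property therefore gives

$$
D=\sum_{\ell=1}^{J+1}\mathbb E[\Xi_\ell\mid\Omega]. \tag{4.3}
$$

Rounding changes a matrix of singular vectors by at most $1/m$ in norm. Hence

$$
\|(I-V_\Omega)\Xi_\ell\|\le(r_\ell^{-1/2}+m^{-1})\|\Xi_\ell\|_F,
$$

which also holds trivially for $\ell=J+1$. By (4.2) and (4.3),

$$
\big(\mathbb E\|(I-V_\Omega)D\|^4\big)^{1/4}\lesssim J\sigma^{-1}\sqrt{m\log d}\lesssim\gamma^{-1}\sqrt m\log^2d,
$$

and $\mathbb E\|D\|_F^2\lesssim\sigma^{-2}\bar s\log d$. Lastly, $D=\mathbb E[G_J/\sigma\mid\Omega]$ implies $H(A)\preceq m\sigma^{-2}I$. Parts 2 and 3 follow for large $C_0$. ∎

## 5. Controlling the Posterior Distribution

We simulate the method while keeping a growing *record*. It includes subspaces $\mathcal L\subset\mathbb R^{d'}$ and $\mathcal X\subset\mathbb R^d$, with projectors $\Pi$ and $P$. The record may contain exact real numbers.

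**Procedure 1.**

1. **Initialization.** Set $\mathcal L=\{0\}$ and $\mathcal X=\operatorname{span}(e_d)$, and record $\Theta e_d$.
2. **Reference stage**, performed once before the first epoch. Draw standard $\tilde Z_1,\dots,\tilde Z_k\in\mathbb R^{m\times d'}$. Record all $\tilde Z_j$ and $\tilde Z_j\Theta$, and add the rows of the $\tilde Z_j$ to $\mathcal L$.
3. **Phase $t$ of a sampling stage.** Apply Proposition 4.1 to the map from the block to the next state, and call the resulting functions $F^{(t)}$ and $H_t$.
   - Let $\mathcal H_t$ be the span of the eigenvectors of $\hat H_t=\frac1k\sum_jH_t(\tilde Z_j\Theta)$ with eigenvalues above $\tau^2/\sqrt k$.
   - Draw a standard $Z_t$, and then $\Omega_t$ with probabilities $F^{(t)}_\omega(Z_t\Theta)$. The new state is $W_{\Omega_t}$.
   - With $V_t=V_{\Omega_t}$, record $\Omega_t$, $V_tZ_t$ and $\bar A_t=V_tZ_t\Theta$. Add the rows of $V_tZ_t$ to $\mathcal L$.
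4. **Gradient stage.** If $\nabla f(x)$ is requested, put $u=(x,-1)$. Add $\Theta u$ to $\mathcal L$, record $\Theta^\top\Theta u$, and update the state.
5. **Closing**, performed after every stage. Enlarge $\mathcal X$ by $\Theta^\top\mathcal L$ and by the spaces $\mathcal H_t$ of this stage. Also add $(x,-1)$ if $x$ is a pending gradient point or the output. Record $\Theta P$.

Given $\Theta$, the states have their original law and are independent of the reference stage. In step 4, the vector $\Theta u$ is known from the preceding closing.

Since $\dim\mathcal H_t\le\sqrt k\,\bar s/m\lesssim dK^{-101}$, both $\dim\mathcal L$ and $\dim\mathcal X$ are

$$
O(km+K^{71}\cdot dK^{-101}+K^7)=O(dK^{-12}).
$$

In particular, they never exceed $r$.

A *checkpoint* is a fixed position in the schedule, immediately before or after a closing. At a checkpoint, the unknown part of $\Theta$ is

$$
\Theta_\perp=(I-\Pi)\Theta(I-P).
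$$

Let $\mathcal E$ be the space of matrices of the form $(I-\Pi)B(I-P)$, and let $\Gamma$ be centered Gaussian on $\mathcal E$ with covariance $I/d$.

**Lemma 5.1.** *Given the record at a checkpoint, $\Theta_\perp$ has a positive smooth density $h$ with respect to the law of $\Gamma$, and*

$$
\nabla\log h(\Theta_\perp)=(I-\Pi)\Big(\sum_tS_t\Big)(I-P).
$$

*The sum is over the completed phases, and with $D_t=\nabla\log F^{(t)}_{\Omega_t}(Z_t\Theta)$,*

$$
S_t=\mathbb E\big[Z_t^\top(I-V_t)D_t\;\big|\;\Theta,\text{ record through phase }t\big].
$$

*Each matrix $S_t\Theta^\top$ is symmetric.*

*Proof.* For a standard $Z$, define

$$
h_t(\Theta')=\mathbb E_ZF^{(t)}_{\Omega_t}\big(\bar A_t+(I-V_t)Z\Theta'\big).
$$

For a fixed projector $V$, the matrices $VZ$ and $(I-V)Z$ are independent. Hence, on the set $\{\Theta':V_tZ_t\Theta'=\bar A_t\}$, the likelihood of the observation $(\Omega_t,V_tZ_t)$ is proportional to $h_t(\Theta')$.

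Every other observation is an independent draw, or a linear measurement of $\Theta$ whose coefficients are determined by the preceding record. Together, these measurements determine exactly $\Pi\Theta$ and $\Theta P$. By successive applications of Bayes' rule, the posterior is the Gaussian law on the corresponding affine space, reweighted by $\prod_th_t$. Differentiation under the expectation gives $\nabla\log h_t(\Theta)=S_t$.

Finally, $h_t(O\Theta')=h_t(\Theta')$ for every orthogonal $O$. Thus $\langle S_t,B\Theta\rangle=0$ for every skew-symmetric $B$, which is the asserted symmetry. ∎

**Proposition 5.2.** *At every checkpoint,*

$$
\mathbb E\big(d^{-1}\|\nabla\log h(\Theta_\perp)\|-K^{-5}\big)_+\lesssim K^{-12}.
$$

*Proof.* Let $\mathbb E_{t-1}$ denote expectation given $\Theta$ and the record before phase $t$. We split $S_t$ into its drift $M_t=\mathbb E_{t-1}S_t$ and a martingale difference.

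**The martingale.** Proposition 4.1(2) holds conditionally on $Z_t$ and $\Theta$. By Jensen's inequality, for each unit vector $v$,

$$
\mathbb E_{t-1}\|S_t^\top v\|^2\le\tau^2\,\mathbb E\|Z_tv\|^2=m\tau^2,\qquad\mathbb E_{t-1}\|S_t\|^4\lesssim\tau^4d^2. \tag{5.1}
$$

Fix $\Theta$ in the event of Lemma 3.2. The symmetric matrices $Y_t=S_t\Theta^\top$ satisfy $Y_t^2=S_t\Theta^\top\Theta S_t^\top$, so $\mathbb E_{t-1}Y_t^2\preceq9m\tau^2I$. Moreover, $S_t=Y_t\Theta(\Theta^\top\Theta)^{-1}$, and the factor multiplying $Y_t$ has norm at most $4/\gamma$. Lemma A.1 and $\tau\le K^{-34}\sqrt d$ give

$$
\mathbb E\Big\|\sum_t(S_t-M_t)\Big\|\lesssim\frac{\tau\log d}{\gamma}\Big(\sqrt{K^{71}m}+K^{71/4}\sqrt d\Big)\lesssim K^{-15}d. \tag{5.2}
$$

By (5.1), the remaining values of $\Theta$ contribute $O(K^{71}d\,e^{-c\gamma^2d})$. Since $\gamma^2d\ge K^{198}$, the bound (5.2) also holds unconditionally.

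**The drift.** Put $\bar H_t=\mathbb E_{t-1}H_t(Z_t\Theta)$. For unit vectors $u$ and $v$, the Cauchy–Schwarz inequality gives

$$
|v^\top M_tu|=\big|\mathbb E_{t-1}\langle Z_tv,(I-V_t)D_tu\rangle\big|\le\sqrt{m\,u^\top\bar H_tu}. \tag{5.3}
$$

In particular, $\|M_t\|\le Km$. At most $K^{64}$ phases belong to a stage that is not yet closed. Their total drift has norm at most $K^{65}m\le K^{-5}d$.

For every other phase, $\mathcal H_t\subset\mathcal X$. Hence (5.3) implies

$$
\|M_t(I-P)\|^2\le m\big(\tau^2k^{-1/2}+\|\hat H_t-\bar H_t\|\big).
$$

Condition on $\Theta$ and on the state before phase $t$. The matrices $H_t(\tilde Z_j\Theta)$ are then independent, have mean $\bar H_t$, and have norm at most $\tau^2$. Proposition 2.2 gives $\mathbb E\|\hat H_t-\bar H_t\|\lesssim\tau^2k^{-1/2}\log d$. Summing over these phases and using $\log^2d\le K$, we obtain

$$
\sum_t\mathbb E\|M_t(I-P)\|\lesssim K^{71}\cdot Km\cdot k^{-1/4}K^{1/4}\le K^{-12}d.
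$$

The claim now follows from Lemma 5.1. ∎

In the gradient-only model of [7], the unexplored part of the matrix keeps its distribution exactly. The next result replaces that property in the presence of samples.

**Proposition 5.3.** *Fix a checkpoint. Let $\mathcal V\subset\mathcal L^\perp$ and $\mathcal Y\subset\mathcal X^\perp$ be subspaces of dimension at most $r$ that are determined by the record. With probability $1-O(K^{-8})$, all $v\in\mathcal V$, $w\in\mathcal Y$ and $z\in\mathcal X^\perp$ satisfy:*

1. $|\langle v,\Theta_\perp w\rangle|\le\eta\|v\|\|w\|$;
2. $\|\Theta_\perp w\|\ge(1-\eta)\|w\|$;
3. $\|\Theta_\perp^\top v\|\le(1+\eta)\|v\|$;
4. $\|v+\Theta_\perp z\|\ge\frac13\sqrt\gamma\,\|v\|-\eta\|z\|$.

*Proof.* Condition on the record. By Proposition 2.1, with probability $1-O(e^{-r/2})$, the matrix $\Gamma$ satisfies parts 1–3 with $3\sqrt{r/d}=3K^{-5}$ in place of $\eta$.

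The orthogonal complement of the range of $\Gamma$ in $\mathcal L^\perp$ is uniformly distributed. Its dimension $p$ satisfies $p\ge\gamma d-r\ge\gamma d/2$. By rotational invariance, we may instead regard this complement as fixed and $\mathcal V$ as the range of a standard matrix. By Proposition 2.1, with probability $1-O(e^{-r/2})$, every unit vector of $\mathcal V$ has a projection onto the complement of length at least

$$
\frac{\sqrt p-2\sqrt r}{\sqrt{d'}+2\sqrt r}\ge\tfrac13\sqrt\gamma.
$$

Thus $\Gamma$ satisfies part 4 with $0$ in place of $\eta$.

Now apply Lemma A.2 conditionally on the record. By Proposition 5.2 and Markov's inequality, the resulting coupling satisfies

$$
\|\Theta_\perp-\Gamma\|\le K^{-5}+\eta/2
$$

with probability $1-O(K^{-8})$. Since $4K^{-5}+\eta/2\le\eta$, all four properties transfer to $\Theta_\perp$. ∎

## 6. Complexity Analysis

### 6.1. Lower Bound

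We measure the budget of a method by

$$
\mathcal B:=1+Q+T/n.
$$

**Theorem 6.1.** *There are absolute constants $c,C>0$ with the following property. Let $n\ge3$ and $\kappa\ge C$, and let a method satisfy Assumption 3.1 with*

$$
1\le b\le\frac{n}{(\kappa\log n)^C},\qquad s\le\frac{n^2}{(\kappa\log n)^C},\qquad\mathcal B\le c\sqrt\kappa. \tag{6.1}
$$

*Run it on the random instance (3.1). With probability at least $0.99$, the Hessian has condition number at most $\kappa$, we have $f(0)\le1$ and $f^\star\le5/\sqrt\kappa$, and*

$$
f(\hat x)\ge\frac c{\mathcal B},\qquad\|\hat x-x^\star\|^2\ge\Big(1-\frac{C\mathcal B}{\sqrt\kappa}\Big)\|x^\star\|^2. \tag{6.2}
$$

The proof is given in Appendix B. For $\mathcal B=o(\sqrt\kappa)$, the second inequality says that the output is essentially no closer to $x^\star$ than the origin is.

**Corollary 6.2.** *Fix $\delta\in(0,1)$, and let $n$ and $\kappa$ be sufficiently large. Consider a method with $b\le n^{1-\delta}$ and $s\le n^{2-\delta}$. Suppose that, on every centered Gaussian instance with condition number at most $\kappa$, it achieves*

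$$
f(\hat x)\le10f^\star\qquad\text{or}\qquad\|\hat x-x^\star\|\le\tfrac12\|x^\star\|
$$

*with probability at least $0.1$. Then $Q+T/n\gtrsim\min\{\sqrt\kappa,\,n^{\delta/(4C)}\}$.*

*Proof.* Apply Theorem 6.1 with $\kappa'=\min\{\kappa,n^{\delta/(2C)}\}$. If $\mathcal B/\sqrt{\kappa'}$ is below a small absolute constant, then (6.2) excludes both guarantees. ∎

**Corollary 6.3.** *Under (6.1), for every $N\ge n^3$, there is a random least squares problem with $N$ components for which the conclusions of Theorem 6.1 hold with probability at least $0.98$. Here minibatches are drawn uniformly with replacement, and gradient requests return the exact gradient of the finite sum.*

*Proof.* Let $O\in\mathbb R^{N\times d}$ have uniformly distributed orthonormal columns, independently of $\Theta$. Take the rows of $\sqrt N\,O\Sigma^{1/2}$ as data. Their average loss is exactly $f$.

By (6.1) we may assume $T\le n^{1.1}$, so an index is repeated with probability at most $T^2/N=o(1)$. Any $T$ distinct rows of $\sqrt N\,O$ approach a standard matrix in total variation when $Td/N\to0$ [15]. Increasing $C$ makes $n$ so large that these two errors sum to at most $0.01$. ∎

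**Remark 6.4.** The minibatch labels cancel in (1.2), as they do in SVRG. Replacing $y$ by $\langle a,x^\star\rangle$ changes neither $\nabla f$ nor the iterates. For such methods, the distance bound in (6.2) therefore also holds on noiseless problems.

### 6.2. Sharpness

The following known upper bounds are stated in exact arithmetic. On the instances of Lemma 3.2, accelerated gradient descent reaches $f(\hat x)=O(f^\star)$ with $T=0$ and $Q=O(\sqrt\kappa\log\kappa)$. The method of [14] reaches this accuracy in expectation with $Q=0$ and $T=O(n\sqrt\kappa\log(n\kappa))$. Both methods store $O(n)$ numbers. Hence each term of the lower bound is tight up to a logarithm.

The restriction on memory is essential. Ordinary least squares stores $O(n^2)$ numbers and satisfies

$$
\mathbb Ef(\hat x)=f^\star\Big(1+\frac{n}{T-n-1}\Big).
$$

It attains $2f^\star$ with $T=2n+1$, for every $\kappa$.

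## 7. Conclusion

For least squares with memory and batches as in (6.1), the worst-case number of full gradients plus groups of $n$ samples is $\sqrt\kappa$, up to a logarithmic factor. Implicit and second-order minibatch steps can improve stability and exploit favorable spectra, but they cannot lower this order.

Three extensions remain open: noiseless labels for arbitrary methods, memory equal to a constant times $n^2$, and data sets small enough for the same components to be sampled many times.

## Appendix A. Auxiliary Results

### A.1. Preparatory Lemmas

**Lemma A.1.** *Let $Y_1,\dots,Y_M$ be adapted symmetric matrices of order $p\ge2$ with $\mathbb E_{t-1}Y_t^2\preceq vI$ and $\mathbb E\|Y_t\|^4\le\ell^4$. Then*

$$
\mathbb E\Big\|\sum_t(Y_t-\mathbb E_{t-1}Y_t)\Big\|\lesssim\big(\sqrt{Mv}+M^{1/4}\ell\big)\log p.
$$

*Proof.* Split $Y_t$ according to whether $\|Y_t\|\le M^{1/4}\ell$, and center both parts. Proposition 2.2 applies to the bounded parts. The other parts contribute at most $2M\ell^4/(M^{1/4}\ell)^3=2M^{1/4}\ell$. ∎

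**Lemma A.2.** *Let $\Gamma$ be centered Gaussian with covariance $I/d$ on a space of matrices. Let $X$ have a positive smooth density $h$ with respect to its law, and suppose that $\mathbb E\|\nabla\log h(X)\|<\infty$. There is a coupling such that, for all $u\ge0$,*

$$
\mathbb E(\|X-\Gamma\|-u)_+\le\mathbb E\big(d^{-1}\|\nabla\log h(X)\|-u\big)_+.
$$

*Proof.* We use the classical synchronous coupling. The Langevin diffusion of a positive smooth probability density on Euclidean space does not explode and preserves that density [4, Sec. 3.2]. Hence there is a stationary process $(X_t)_{t\le0}$, with the law of $X$ at each time, that solves

$$
\mathrm dX_t=\big(-X_t+d^{-1}\nabla\log h(X_t)\big)\,\mathrm dt+\sqrt{2/d}\,\mathrm dB_t.
$$

Variation of constants gives

$$
X_0=\sqrt{2/d}\int_{-\infty}^0e^t\,\mathrm dB_t+\frac1d\int_{-\infty}^0e^t\,\nabla\log h(X_t)\,\mathrm dt.
$$

The first term has the law of $\Gamma$. Jensen's inequality and stationarity give the required bound for the second. ∎

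### A.2. Proof of Lemma 3.2

The bounds on $\Theta$ follow from Proposition 2.1 and chi-square concentration.

Write $\Theta=[\Theta_1,\vartheta]$, where $\vartheta$ is the last column. Then $\nabla^2f=\Theta_1^\top\Theta_1+\gamma^2I$ and $2f(0)=\|\vartheta\|^2+\gamma^2$, which gives the bounds on these two quantities.

Let $x^0=(\Theta_1^\top\Theta_1)^{-1}\Theta_1^\top\vartheta$. The classical distributions for Gaussian regression are

$$
\|x^0\|^2\sim\chi^2_n/\chi^2_{d'-n+1},\qquad\|\Theta_1x^0-\vartheta\|^2\sim\chi^2_{d'-n}/d.
$$

With the stated probability, these are within ten percent of $1/\gamma$ and $\gamma$, respectively. Hence

$$
2f^\star\le2f(x^0)\le2.2\gamma+\gamma^2\le3\gamma.
$$

Finally, $x^\star=(\nabla^2f)^{-1}\Theta_1^\top\Theta_1x^0$ and $\sigma_{\min}(\Theta_1)\ge\gamma/4$ imply $\|x^\star\|\ge\|x^0\|/17$. ∎

## Appendix B. Proof of the Lower Bound

For suitable $c$ and $C$, condition (6.1) implies (3.2). We show that the following invariant holds after every closing, with a slowly increasing $\alpha\in[\lambda,2\lambda]$:

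$$
\|\Pi\Theta u\|^2+\alpha\|(I-\Pi)\Theta u\|^2\ge\lambda^2\|u\|^2+\tfrac\lambda4u_d^2\qquad\text{for all }u\in\mathcal X. \tag{B.1}
$$

Consider one stage. Unmarked objects refer to its start, and a superscript $+$ refers to the end of its closing. Put $\Delta=\Pi^+-\Pi$ and $\mathcal Y=\mathcal X^+\cap\mathcal X^\perp$.

**Lemma B.1.** *Suppose that, for some $\rho>0$ and all $u\in\mathcal X$ and $w\in\mathcal Y$,*

$$
\begin{aligned}
&\text{(a)}\quad\|\Delta\Theta u\|^2\le\rho\|(I-\Pi)\Theta u\|^2,\\
&\text{(b)}\quad\|\Delta\Theta w\|\le(1+\lambda)\|w\|,\\
&\text{(c)}\quad\|(I-\Pi^+)\Theta w\|^2\ge(1-\lambda)\|w\|^2,\\
&\text{(d)}\quad|\langle(I-\Pi^+)\Theta u,\Theta w\rangle|\le\lambda\sqrt\rho\,\|(I-\Pi)\Theta u\|\,\|w\|.
\end{aligned}
$$

*If (B.1) holds before the stage with $\alpha\ge\lambda$, then it holds afterwards with $\alpha^+=\alpha+15\rho\lambda^2$, provided that $\alpha^+\le2\lambda$.*

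*Proof.* Since $\Theta^\top\mathcal L\subset\mathcal X$ and $e_d\in\mathcal X$, we have $\Pi\Theta w=0$ and $w_d=0$. Write $B=\|(I-\Pi)\Theta u\|$, $p=\Delta\Theta u$ and $q=\Delta\Theta w$. By (c), (d) and Young's inequality,

$$
\|(I-\Pi^+)\Theta(u+w)\|^2\ge(1-\lambda\rho)B^2-\|p\|^2+(1-2\lambda)\|w\|^2.
$$

Define

$$
\beta=\frac{\alpha^+(1-2\lambda)-\lambda^2}{(1+\lambda)^2},\qquad\text{so that}\qquad0\le\alpha^+-9\lambda^2\le\beta\le2\lambda.
$$

By (b), the slack in the new invariant at $u+w$, minus the slack in the old invariant at $u$, is at least

$$
(\alpha^+-\alpha-2\rho\lambda^2)B^2+\|p+q\|^2+\beta\|q\|^2-\alpha^+\|p\|^2.
$$

Minimization over $q$ gives

$$
\|p+q\|^2+\beta\|q\|^2\ge\frac\beta{1+\beta}\|p\|^2\ge(\alpha^+-13\lambda^2)\|p\|^2.
$$

The difference of the slacks is therefore at least $13\lambda^2(\rho B^2-\|p\|^2)$. This is nonnegative by (a). ∎

*Proof of Theorem 6.1.* We work on the event of Lemma 3.2. We verify (a)–(d) with $\rho=1$ for gradient stages and $\rho=10K^{-6}$ for all other stages.

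**Conditions (c) and (d).** Immediately before the closing, the record determines $\mathcal Y$ and $\mathcal V=(I-\Pi^+)\Theta\mathcal X$. At this checkpoint, $\Theta_\perp=(I-\Pi^+)\Theta(I-P)$. Parts 2 and 1 of Proposition 5.3 give (c) and (d), because $2\eta\le\lambda$ and $\eta\le\lambda\sqrt\rho$.

**Conditions (a) and (b) in a gradient stage.** Condition (a) is trivial. The range of $\Delta$ has dimension at most one and is determined by the record at the start of the stage. Part 3 of Proposition 5.3, applied at that checkpoint, gives (b).

**Conditions (a) and (b) in the other stages.** Stack the matrices $Z_t$, or $\tilde Z_j$, of the stage into one standard matrix $Z$. It is independent of $\Theta$ and of the preceding record. With $\mu=K^{-3}\sqrt d$, it has at most $\mu^2$ rows, and $r\le\mu^2$.

Put $\bar Z=Z(I-\Pi)$. By Proposition 2.1, with probability $1-O(e^{-\mu^2/2})$,

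$$
\sigma_{\min}(\bar Z)\ge\sqrt{d'}-3\mu,\qquad\|\bar Z\Theta\|\le\sqrt{d'}+1+6\mu,
$$

and $\|\bar Zv\|\le3\mu\|v\|$ for all $v\in(I-\Pi)\Theta\mathcal X$.

The range of $\Delta$ lies in the row space of $\bar Z$. Hence $\|\Delta v\|\le\|\bar Zv\|/\sigma_{\min}(\bar Z)$ for every $v$. This gives (a). It also gives $\|\Delta\Theta\|\le1+O(K^{-3})\le1+\lambda$, and thus (b).

**Induction.** There are at most $K^7$ stages, so all these conditions hold together with probability $1-O(1/K)$. Initially, (B.1) holds with $\alpha=\lambda$, because $\|\Theta e_d\|^2\ge1/2$ and $\lambda\le1/4$.

The values of $\rho$ sum to at most $12R$. The total increase in $\alpha$ is therefore at most $180R\lambda^2=\lambda$. By Lemma B.1, the invariant holds after the last closing with $\alpha\le2\lambda$.

**Objective value.** The vector $\hat u=(\hat x,-1)$ belongs to the final $\mathcal X$. Since $\alpha\le1$, (B.1) gives

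$$
2f(\hat x)\ge\|\Theta\hat u\|^2\ge\lambda/4.
$$

As $R\le4\mathcal B$, this proves the first inequality in (6.2).

**Distance to the solution.** Write $u^\star=(x^\star,-1)=u+z$ with $u\in\mathcal X$ and $z\perp\mathcal X$. Lemma 3.2 gives

$$
\|\Theta u^\star\|^2+\gamma^2\|u^\star\|^2=2f^\star\le3\gamma.
$$

Since $\Pi\Theta z=0$, it follows that $\|\Pi\Theta u\|^2\le3\gamma$.

Apply part 4 of Proposition 5.3 at the final checkpoint, with $\mathcal V=(I-\Pi)\Theta\mathcal X$. This yields

$$
\tfrac13\sqrt\gamma\,\|(I-\Pi)\Theta u\|\le\sqrt{3\gamma}+\eta\sqrt{3/\gamma}\le2\sqrt\gamma.
$$

Inserting both estimates in (B.1), we obtain $\lambda^2\|u\|^2\le3\gamma+72\lambda\le75\lambda$. Because $\hat u\in\mathcal X$,

$$
\|\hat x-x^\star\|^2\ge\|z\|^2\ge\|x^\star\|^2-75/\lambda.
$$

The second inequality in (6.2) follows from $\|x^\star\|^2\gtrsim\sqrt\kappa$ and $1/\lambda\lesssim\mathcal B$.

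For every fixed seed, the total failure probability is $O(1/K)$, which is at most $0.01$ for large $C_0$. Averaging over the seed completes the proof. ∎

## References

[1] J. M. Altschuler and S. Chewi, *Shifted composition II: shift Harnack inequalities and curvature upper bounds*, preprint, 2024.

[2] Y. Arjevani and O. Shamir, *Oracle complexity of second-order methods for finite-sum problems*, ICML, 2017.

[3] H. Asi and J. C. Duchi, *Stochastic (approximate) proximal point methods: convergence, optimality, and adaptivity*, SIAM J. Optim., 29 (2019).

[4] D. Bakry, I. Gentil, and M. Ledoux, *Analysis and Geometry of Markov Diffusion Operators*, Springer, 2014.

[5] L. P. Barnes, Y. Han, and A. Özgür, *Lower bounds for learning distributions under communication constraints via Fisher information*, J. Mach. Learn. Res., 21 (2020).

[6] M. Blanchard, *Gradient descent is Pareto-optimal in the oracle complexity and memory tradeoff for feasibility problems*, FOCS, 2024.

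[7] M. Braverman, E. Hazan, M. Simchowitz, and B. Woodworth, *The gradient complexity of linear regression*, COLT, 2020.

[8] Q. Chen, S. Ding, and C. Fang, *Accelerating single-pass SGD for generalized linear prediction*, arXiv:2603.01951, 2026.

[9] Y. Dagan, G. Kur, and O. Shamir, *Space lower bounds for linear prediction in the streaming model*, COLT, 2019.

[10] K. R. Davidson and S. J. Szarek, *Local operator theory, random matrices and Banach spaces*, in Handbook of the Geometry of Banach Spaces, Vol. I, 2001.

[11] M. Dereziński, D. LeJeune, D. Needell, and E. Rebrova, *Fine-grained analysis and faster algorithms for iteratively solving linear systems*, preprint, 2024.

[12] M. Göös, T. Pitassi, and T. Watson, *Query-to-communication lifting for BPP*, FOCS, 2017.

[13] N. Halko, P.-G. Martinsson, and J. A. Tropp, *Finding structure with randomness*, SIAM Rev., 53 (2011).

[14] P. Jain, S. M. Kakade, R. Kidambi, P. Netrapalli, and A. Sidford, *Accelerating stochastic gradient descent for least squares regression*, COLT, 2018.

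[15] T. Jiang and Y. Ma, *Distances between random orthogonal matrices and independent normals*, Trans. Amer. Math. Soc., 372 (2019).

[16] J. Kelner, A. Marsden, V. Sharan, A. Sidford, G. Valiant, and H. Yuan, *Big-step-little-step: efficient gradient methods for objectives with multiple scales*, COLT, 2022.

[17] A. Marsden, V. Sharan, A. Sidford, and G. Valiant, *Efficient convex optimization requires superlinear memory*, COLT, 2022.

[18] A. Milzarek, F. Schaipp, and M. Ulbrich, *A semismooth Newton stochastic proximal point algorithm with variance reduction*, arXiv:2204.00406, 2022.

[19] R. Raz, *Fast learning requires good memory: a time-space lower bound for parity learning*, FOCS, 2016.

[20] F. Schaipp, R. M. Gower, and A. Taylor, *Step-size stability in stochastic optimization: a theoretical perspective*, arXiv:2602.09842, 2026.

[21] V. Sharan, A. Sidford, and G. Valiant, *Memory-sample tradeoffs for linear regression with small error*, STOC, 2019.

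[22] C. Traoré, V. Apidopoulos, S. Salzo, and S. Villa, *Variance reduction techniques for stochastic proximal point algorithms*, arXiv:2308.09310, 2023.

[23] J. A. Tropp, *Freedman's inequality for matrix martingales*, Electron. Commun. Probab., 16 (2011).

[24] B. Woodworth and N. Srebro, *Tight complexity bounds for optimizing composite objectives*, NeurIPS, 2016.
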